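\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{url,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\VV}{\mathcal V}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\corank}{\operatorname{corank}}
\newcommand{\ord}{\operatorname{ord}}
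\newcommand{\vol}{\operatorname{vol}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Lower order singularity asymptotics]{Lower order singularity asymptotics for discrete random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the second order singularity conjecture of Kahn, Koml\'os and
Szemer\'edi: an $n\times n$ matrix of independent uniform signs is singular
with probability
\[
4\binom n2 2^{-n}+(16+o(1))\binom n4\Bigl(\frac38\Bigr)^n.
\]
We also identify the next two terms, which leaves a remainder
$(1/4+o(1))^n$. More generally, for entries uniform on a fixed set of
$q\ge2$ complex numbers and every fixed $k\ge1$, we determine the
probability that the corank is at least $k$ up to an error
$q^{-(k+1)n+o(n)}$. As an application we prove the
Kalai--Linial--Odlyzko conjecture on spans of random sign vectors.
\end{abstract}
\maketitle

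\section{Introduction}

Write $P_n$ for the singularity probability of an $n\times n$ matrix $B_n$
of independent uniform signs. The cheapest way to make $B_n$ singular is to
make two rows or two columns proportional. The next cheapest is to make a
signed sum of four rows or four columns vanish. Kahn, Koml\'os and
Szemer\'edi \cite{KKS} conjectured that these two mechanisms give the first
two terms of $P_n$:
\begin{align}
P_n-4\binom n2 2^{-n}\sim16\binom n4\Bigl(\frac38\Bigr)^n.
\label{eq:kks}
\end{align}
Arratia and DeSalvo extended the prediction to all orders in Conjectures~1
and~2 of \cite{AD}. For every $\lambda>0$, relations of bounded length should
account for $P_n$ up to an error $o(\lambda^n)$.

The limit $P_n\to0$ is due to Koml\'os \cite{Komlos}, and exponential decay
was established in \cite{KKS}. After improvements by Tao and Vu
\cite{TV06,TV} and by Bourgain, Vu and Wood \cite{BVW}, Tikhomirov \cite{Tik}
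proved that $P_n=(1/2+o(1))^n$. Jain, Sah and Sawhney \cite{JSS} found the
leading term for finitely supported real laws that are not uniform on their
support.

The uniform case was recently settled by Hu, Song and Wu \cite{HSW}. Let
$M_n$ have independent entries distributed as $\xi$, where $\xi$ is uniform
on a fixed set $S$ of $q\ge2$ numbers. For real $S$ they proved that the
least singular value satisfies
\begin{align}
\PP\left(s_n(M_n)\le z/\sqrt n\right)\le Cz+a_n(S)+C'n^{1+\varepsilon}q^{-n},
\label{eq:hsw}
\end{align}
where, with $\xi'$ an independent copy of $\xi$,
\[
a_n(S)=2n\PP(\xi=0)^n+n(n-1)\bigl(q^{-n}+\PP(\xi=-\xi')^n\bigr).
\]
In particular, $P_n=4\binom n22^{-n}+O(n^{1+\varepsilon}2^{-n})$. This error
is exponentially larger than the right side of \eqref{eq:kks}.

We reduce the error in the singularity probability from
$n^{1+\varepsilon}q^{-n}$ to $q^{-2n+o(n)}$ and find every term above this
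level. The argument applies to complex supports and to each fixed corank.
Let $X$ be uniform on $S^n$. For a subspace $V\subset\C^n$, put
\[
\rho(V)=\PP(X\cdot v=0\text{ for all }v\in V),\qquad
\VV_{n,k}=\{V:\dim V=k,\ \rho(V)>q^{-k-1}\}.
\]
The members of $\VV_{n,k}$ are supported on fewer than $q^{2k+2}$
coordinates. Up to the choice of these coordinates, they form a finite list
independent of $n$; see Section~\ref{sec:main}.

\begin{theorem}\label{thm:main}
Fix a set $S\subset\C$ of $q\ge2$ points, an integer $k\ge1$, and
$\varepsilon>0$. Then
\begin{align}
\PP(\corank M_n\ge k)=2\sum_{V\in\VV_{n,k}}\rho(V)^n
+O_{S,k,\varepsilon}\bigl(e^{\varepsilon n}q^{-(k+1)n}\bigr).
\label{eq:main}
\end{align}
The same error term bounds the probability that $\corank M_n\ge k$ while
neither $\ker M_n$ nor $\ker M_n^T$ contains a member of $\VV_{n,k}$.
\end{theorem}

The work lies in bounding the contribution of matrices with no short
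relation. Say that a matrix has \emph{$m$-free columns} if every set of at
most $m$ columns is linearly independent. Call it \emph{$m$-free} if its
transpose also has $m$-free columns.

\begin{theorem}\label{thm:free}
Under the assumptions of Theorem~\ref{thm:main}, let $m=q^{6k+26}$. Then
\[
\PP(M_n\text{ is $m$-free and }\corank M_n\ge k)
=O_{S,k,\varepsilon}\bigl(e^{\varepsilon n}q^{-(k+1)n}\bigr).
\]
\end{theorem}

Evaluating the sum in \eqref{eq:main} gives the following asymptotics. Braces
denote Stirling numbers of the second kind.

\begin{corollary}\label{cor:singularity}
For every fixed $\varepsilon>0$,
\begin{align}
P_n={}&4\binom n2\Bigl(\frac12\Bigr)^n+16\binom n4\Bigl(\frac38\Bigr)^n
+64\binom n6\Bigl(\frac5{16}\Bigr)^n\notag\\
&+256\binom n8\Bigl(\frac{35}{128}\Bigr)^n
+O_\varepsilon\Bigl(\bigl(\tfrac14+\varepsilon\bigr)^n\Bigr).
\label{eq:four}
\end{align}
For fixed $k\ge1$ and fixed real $S$, there is $c>0$ such that
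\begin{align*}
\PP(\corank B_n\ge k)&=(1+O(e^{-cn}))\,2^{k+1}
\genfrac\{\}{0pt}{}{n}{n-k}2^{-kn},\\
\PP(M_n\text{ is singular})&=(1+O(e^{-cn}))\,a_n(S).
\end{align*}
\end{corollary}

This proves \eqref{eq:kks}, and the second part of Theorem~\ref{thm:main}
gives the first four assertions of Conjecture~1 in \cite{AD}. The base $1/4$
in \eqref{eq:four} cannot be lowered: by Theorem~1 in \cite{AD}, the
remainder is at least $(4/3+o(1))n^54^{-n}$. The corank formula sharpens the
estimate $(2^{-k}+o(1))^n$ of Jain, Sah and Sawhney \cite{JSSrank}.

Theorem~\ref{thm:free} also determines how often a random subspace contains
an unexpected sign vector.

\begin{corollary}\label{cor:span}
Let $3\le r\le n-1$, and let $X_1,\ldots,X_r$ be independent and uniform on
$\{-1,1\}^n$. The probability that their span contains a sign vector other
than $\pm X_1,\ldots,\pm X_r$ is
\[
4\binom r3\Bigl(\frac34\Bigr)^n+O\Bigl(n^6\Bigl(\frac58\Bigr)^n\Bigr).
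\]
\end{corollary}

The leading term was proved by Odlyzko \cite{Odlyzko} for
$r\le n-10n/\log n$, and in \cite{KKS} for $r\le n-C$. Its validity up to
$r=n-1$ is the Kalai--Linial--Odlyzko conjecture. In that range Xie
\cite{Xie} obtained the upper bound $O_A(n^{-A})$ for every $A$. Section~1.3
of \cite{Xie} also discusses an earlier claimed proof by Irmatov and reports
unresolved issues in it.

We do not prove the Arratia--DeSalvo conjecture to all orders. It would
require the bound $o(\lambda^n)$ in Theorem~\ref{thm:free} for every
$\lambda>0$, with $m$ depending on $\lambda$, and our method stops at
$q^{-2n+o(n)}$ when $k=1$. Our results also concern exact singularity only:
we do not improve \eqref{eq:hsw} for $z>0$.

The main new ingredient is a large deviation bound for the arithmetic height
of a random kernel. A singular matrix always has a left or a right kernel of
abnormally small height. We show that this abnormality costs a factor
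$q^{-n+o(n)}$, in addition to the usual cost of placing the last row in a
hyperplane.

\subsection{Notation}

A \emph{random matrix} always has independent entries uniform on $S$. We write
$x\cdot y=\sum_ix_iy_i$, and $\rho(v)=\PP(X\cdot v=0)$ with $X$ of the same
length as $v$. The submatrix of $B$ on rows $I$ and columns $J$ is $B_{I,J}$,
and $B_{\cdot j}$ is the $j$th column. The volume of a family of vectors is
the square root of its Hermitian Gram determinant, and $\vol(U)$ is the volume
of the columns of $U$.

For a number field $K$, we write $\OO$ for its ring of integers and
$\kappa=[K:\Q]$. The letter $\sigma$ ranges over the $\kappa$ embeddings
$K\to\C$, and $\pp$ ranges over the nonzero prime ideals of $\OO$. The norm of
a fractional ideal $\mathfrak a$ is $\Nm\mathfrak a$, and $\ord_\pp$ is the
valuation at $\pp$.

Positive constants $c,C$ may depend on every fixed parameter, but not on $n$.
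The same applies to the meaning of ``large $n$''.

\subsection{Organization}

Section~\ref{sec:overview} describes the strategy. Section~\ref{sec:count}
contains the combinatorial estimates. Section~\ref{sec:padic} bounds the
concentration of kernel vectors, and Section~\ref{sec:heights} proves the
height estimate. Section~\ref{sec:main} combines them and derives the
corollaries.

\section{Outline of the proof}\label{sec:overview}

In this section we take $S\subset\Z$ and $k=1$. A general support is first
specialized to a set of algebraic integers.

\subsection{Related work}

The upper bounds in \cite{Tik,JSS,HSW} expose $n-1$ rows and then estimate the
probability that the last row falls in their span. That probability is at
least $q^{-n}$. To go further, one must show that the first $n-1$ rows are
already atypical whenever they extend to an $m$-free singular matrix.

Xie \cite{Xie} found an arithmetic obstruction of this kind. The last
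coefficient of a primitive relation divides the maximal minors of the other
vectors. Building on work of Maples and of Nguyen and Wood \cite{NW} on
cokernels, Xie bounded the probability of a large common divisor by any power
of $1/n$. Our height estimate plays the same role, at the exponential rate
$q^{-n}$.

The closest precedent for our lattice arguments is the work \cite{OAI} on
symmetric sign matrices. It applies the reverse Minkowski theorem of Regev and
Stephens-Davidowitz \cite{RSD} to the quotient by a determinant-minimizing
sublattice, passes to subsets that do not concentrate on proper subspaces, and
bounds the number of cube points in lattices attached to a cokernel. All three
ideas appear below. We use no result of \cite{OAI} as an input.

\subsection{The two kernels}

Let $M$ have corank one, with primitive integer vectors $v\in\ker M$ and
$w\in\ker M^T$. Its adjugate is a nonzero integer multiple of $vw^T$, so
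Hadamard's inequality gives
\[
\norm v_2\norm w_2\le C^nn^{n/2}.
\]
After transposing, we may assume that $\norm v_2\le C^nn^{n/4}$. On the other
hand, the primitive normal to $n-1$ random rows usually has length
$n^{n/2+o(n)}$. Proposition~\ref{prop:height} shows that a length below
$n^{n/3}$ has probability at most $q^{-n+o(n)}$.
Proposition~\ref{prop:kernel} shows that the last row costs another factor
$q^{-n+o(n)}$ when there is no short relation.

\subsection{Kernels of small height}

To prove the height estimate we expose \emph{columns}. If the normal is short,
then the maximal minors are either all small or have a large common divisor.
In both cases one column is a short vector in a lattice of large determinant.
This lattice comes from a short list determined by the other columns.

The reverse Minkowski theorem covers the short vectors of such a lattice by
$e^{o(n)}$ subspaces of linear codimension. If they included $e^{\varepsilon n}$
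points of $S^n$, one of these subspaces would contain exponentially many.
Exchanging a basis of that subspace into the matrix would produce an event of
probability $e^{-cn^2}$. The exchange costs only $e^{o(n^2)}$, so this
possibility is negligible.

\subsection{Concentration of kernel vectors}

We need $\rho(v)\le q^{-n+o(n)}$ for kernel vectors of matrices with $m$-free
columns, outside an event of probability $q^{-2n}$. We use Tikhomirov's
inversion of randomness \cite{Tik} together with the moment expansion over
linear relations from \cite{HSW}; see also \cite{Gong}. We carry this out
modulo powers of one fixed prime. Rounding is then exact, and nearly sparse
vectors become sparse modulo that prime.

\section{Counting points in finite product sets}\label{sec:count}

In this section $S$ lies in a field of characteristic zero unless stated
otherwise. We repeatedly use Odlyzko's observation \cite{Odlyzko}, which holds
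over any field containing $S$. If $W$ is a subspace of codimension $d$, then
\begin{align}
\PP(X\in W)\le q^{-d},
\label{eq:odlyzko}
\end{align}
because $d$ coordinates of a point of $W$ are determined by the others.

\subsection{Subspaces with many points}

The following inequalities are of Hal\'asz type; compare \cite{Halasz,FJZ}.

\begin{lemma}\label{lem:halasz}
Let $\xi_1,\ldots,\xi_N$ be independent and uniform on $S$, and let $L\ge1$
be an integer.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item Let $a_1,\ldots,a_N$ be vectors. If there are $L$ disjoint sets of
indices, each indexing $h$ linearly independent vectors, then
$\PP(\sum_i\xi_ia_i=0)\le L^{-h/2}$.
\item Suppose instead that $S\subset\F_p$ for an odd prime $p$. If at least
$L$ of $a_1,\ldots,a_N\in\F_p$ are nonzero, then
$\PP(\sum_i\xi_ia_i=0)\le p^{-1}+L^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Generate $\xi_i$ by choosing a uniform pair $s_i\ne s_i'$ in $S$ and then a
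uniform member of the pair. Condition on the pairs. Let $G$ be the additive
group generated by the vectors $b_i=(s_i-s_i')a_i$. By Fourier inversion, the
probability is at most
\[
\int\prod_i|\cos\pi\chi(b_i)|\,d\chi,
\]
where $\chi:G\to\R/\Z$ is a Haar distributed character. Keep only the $L$
given sets and apply H\"older's inequality. In case (i), the values
$\chi(b_i)$ within one set are independent and uniform on $\R/\Z$. The claim
follows from
\[
\int_{-1/2}^{1/2}\cos^L(\pi t)\,dt\le\int_\R e^{-\pi^2Lt^2/2}\,dt\le L^{-1/2}.
\]
In case (ii) we obtain $p^{-1}\sum_{|t|<p/2}\cos^L(\pi t/p)$. By monotonicity,
the terms with $t\ne0$ contribute at most the same integral.
\end{proof}

\begin{lemma}\label{lem:rich}
Fix $c,\varepsilon\in(0,1)$. There is $c_{\ref{lem:rich}}>0$ such that for
large $n$, all $s\le(1-c)n$, and independent $X_1,\ldots,X_s$ uniform on $S^n$,
\[
\PP\bigl(|\spn(X_1,\ldots,X_s)\cap S^n|\ge e^{\varepsilon n}\bigr)
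\le e^{-c_{\ref{lem:rich}}n^2}.
\]
\end{lemma}

\begin{proof}
Let $\eta=\min\{1/2,\varepsilon/(4\log q)\}$, and choose an integer $L$ with
$L^{c\eta/2}\ge q$. Set
\[
d=\lfloor n\min\{c,\eta/L\}\rfloor,\qquad h=\lceil\eta d\rceil.
\]
Let $Y$ have as columns $X_1,\ldots,X_s$ and $d$ further independent copies.
If $\beta$ is the probability in the statement, then
\begin{align}
\beta\,(e^{\varepsilon n}q^{-n})^d\le\PP(\rank Y\le s).
\label{eq:richmoment}
\end{align}
Suppose that $\rank Y\le s$, so that $V=\ker Y$ has dimension at least $d$.
We distinguish two cases.

First suppose that there are $L$ disjoint sets of $h$ coordinates, each
linearly independent as functionals on $V$. Some $s$ rows of $Y$ span its row
space and hence determine $V$. Given these rows, each of the other
$n-s\ge cn$ rows annihilates $V$ with probability at most $L^{-h/2}$, by
Lemma~\ref{lem:halasz}(i). This case contributes at most
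$2^nL^{-hcn/2}\le2^nq^{-dn}$.

Otherwise, let $J$ be the union of a maximal collection of such sets. Then
$|J|\le Ld\le\eta n$. The coordinates outside $J$ span a space of functionals
on $V$ of dimension at most $h-1<\eta d$. Hence the submatrix on the columns
$J$ has a kernel of dimension at least $(1-\eta)d$. Choose $J$ and at most
$\eta n$ rows spanning the row space of this submatrix, and apply
\eqref{eq:odlyzko} to the other rows. This case contributes at most
$4^nq^{-(1-\eta)^2dn}$.

Now \eqref{eq:richmoment} gives
$\beta\le2\cdot4^n(q^{2\eta}e^{-\varepsilon})^{dn}
\le2\cdot4^ne^{-\varepsilon dn/2}$, and $d$ is linear in $n$.
\end{proof}

\subsection{Exchanging bases}

We next transfer Lemma~\ref{lem:rich} to sets containing all the columns of an
invertible random matrix.

\begin{proposition}\label{prop:exchange}
Fix $c,\varepsilon\in(0,1)$. There is $\eta>0$ such that the following holds
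for large $n$. Let $\mathcal F$ be a family of subsets of $S^n$ such that
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item each member is covered by at most $e^{\eta n}$ linear subspaces of
dimension at most $(1-c)n$;
\item for every invertible $A\in S^{n\times n}$, at most $e^{\eta n^2}$
members contain all the columns of $A$.
\end{enumerate}
Then the probability that a random $n\times n$ matrix is invertible and has
all its columns in some $\XX\in\mathcal F$ with $|\XX|\ge e^{\varepsilon n}$
is at most $e^{-\eta n^2}$.
\end{proposition}

\begin{proof}
Let $c_0$ be the constant of Lemma~\ref{lem:rich} for $c$ and
$\varepsilon/2$, and take $\eta=\min\{c_0,\varepsilon\}/4$. Fix
$\XX\in\mathcal F$ with $|\XX|\ge e^{\varepsilon n}$. One of the covering
subspaces, say $W_0$, contains at least $e^{-\eta n}|\XX|$ of its points.
Choose a subspace $W\subset W_0$ maximizing
$|W\cap\XX|(1-1/n)^{\dim W}$, and put $s=\dim W$. Then
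\[
|W\cap\XX|\ge\tfrac14e^{-\eta n}|\XX|\ge e^{\varepsilon n/2}.
\]
By maximality, every proper subspace of $W$ misses at least $|W\cap\XX|/n$
points of $W\cap\XX$. Thus $\XX$ contains at least
$(|\XX|/(4ne^{\eta n}))^s$ ordered bases of $W$.

Let $b(\XX)$ count the ordered bases of the whole space contained in $\XX$.
Let $b'(\XX)$ count those whose first $s$ vectors span $W$. Given a basis of
the whole space and a basis of $W$, both in $\XX$, extend the latter by a
subsequence of $n-s$ vectors of the former. The pair can be recovered from the
result, the $s$ discarded vectors, and their positions. Hence
\[
b(\XX)\Bigl(\frac{|\XX|}{4ne^{\eta n}}\Bigr)^s\le2^n|\XX|^s\,b'(\XX),
\qquad\text{so}\qquad b(\XX)\le(8ne^{\eta n})^n\,b'(\XX).
\]
In a basis counted by $b'(\XX)$, an initial segment of length at most $(1-c)n$
spans a subspace with at least $e^{\varepsilon n/2}$ points of $S^n$.
Lemma~\ref{lem:rich} and (ii) therefore give, for large $n$,
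\[
q^{-n^2}\sum_{|\XX|\ge e^{\varepsilon n}}b(\XX)
\le(8ne^{\eta n})^n\,e^{\eta n^2}\,ne^{-c_0n^2}\le e^{-\eta n^2}.
\]
The left side bounds the probability in question.
\end{proof}

\section{\texorpdfstring{$p$}{p}-adic estimates for concentration functions}
\label{sec:padic}

Throughout this section $S\subset\OO$ for a number field $K$, the integer
$k\ge1$ is fixed, and $m=q^{6k+26}$.

\begin{proposition}\label{prop:kernel}
Fix $\varepsilon>0$. Let $n$ be large, and let $B$ be a random
$n_1\times n_2$ matrix with $n-k-1\le n_1,n_2\le n$. The probability that $B$
has $m$-free columns and a nonzero kernel vector $v\in K^{n_2}$ with
$\rho(v)>e^{\varepsilon n}q^{-n}$ is at most $q^{-(k+1)n}$.
\end{proposition}

Infinitely many rational primes split completely in $K$. We may therefore fix
a prime $p\ge m$ and an embedding $\OO\subset\Z_p$ under which the following
are units: all nonzero differences of elements of $S$, and all nonzero
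determinants of order at most $m$ with entries in $S$. For $u\in\Z_p^n$ and
$a\ge0$, define
\[
f_a(u)=p^a\,\PP(X\cdot u\in p^a\Z_p).
\]
Let $\mathcal U_n$ be the set of $u\in\Z_p^n$ with at least $n/2$ unit
coordinates.

\begin{lemma}\label{lem:averaging}
Fix $\varepsilon,L>0$. For large $n$ and every $a\ge0$ with
$p^a\le q^ne^{-\varepsilon n}$, the set $\{u\in\mathcal U_n:f_a(u)\ge3\}$ has
Haar measure at most $e^{-Ln}$.
\end{lemma}

\begin{proof}
Choose an even integer $r$ so large that
\begin{align}
\min\{e^{-\varepsilon d},\,q^dr^{-1/2}\}\le e^{-L-1}\qquad\text{for all }d\ge1.
\label{eq:choicer}
\end{align}
Let $b\ge0$ bound the valuations of all nonzero determinants of order at most
$r$ with entries in $S$. Write $G_a=p^{-a}\Z_p/\Z_p$, and let $\psi$ be the
standard injective character of $\Q_p/\Z_p$. Then
\[
f_a(u)=\sum_{\theta\in G_a}\EE_X\psi(\theta X\cdot u)
=\sum_{\theta\in G_a}\prod_{j=1}^n\varphi(\theta u_j),
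\qquad\varphi(\theta)=\EE\psi(\theta\xi).
\]
Since differences in $S$ are units, $|\varphi(\theta)|<1$ for $\theta\ne0$.
For $a\le b$ and $u\in\mathcal U_n$, it follows that
$f_a(u)\le1+p^be^{-cn}\le2$. We may thus assume that $a>b$, and it suffices to
bound the measure of $\{g\ge1\}$, where $g=f_a-f_b$.

Let $Y$ be a random $n\times r$ matrix. Expanding the $r$th power and
integrating over $u$ gives
\begin{align}
\int g(u)^r\,du=\EE_Y\bigl|\{\theta\in(G_a\setminus G_b)^r:Y\theta=0\}\bigr|.
\label{eq:moment}
\end{align}
Fix $Y$. Let $W\subset\Q_p^r$ be its row space, of codimension $d$, and choose
a nonzero minor $\Delta=\det Y_{I,J}$ of order $r-d$. The kernel of $Y_{I,J}$
on $(\Q_p/\Z_p)^J$ has order $p^{\ord_p\Delta}\le p^b$. Choosing the
coordinates of $\theta$ outside $J$ first, we see that there are at most
$p^{ad+b}$ solutions.

If $W$ contains a coordinate vector $e_i$, Cramer's rule writes $\Delta e_i$
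as a $\Z_p$-combination of rows of $Y$. Then $Y\theta=0$ forces
$\Delta\theta_i=0$, so $\theta_i\in G_b$ and there is no solution. If $W$
contains no coordinate vector, then $d\ge1$ and $W$ is annihilated by a vector
with $r$ nonzero coordinates. By \eqref{eq:odlyzko} and
Lemma~\ref{lem:halasz}(i), a random row then lies in $W$ with probability at
most $\min\{q^{-d},r^{-1/2}\}$.

There are at most $2^{q^r}$ subspaces spanned by subsets of $S^r$. Hence
\eqref{eq:moment} is at most
\[
2^{q^r}p^b\max_{1\le d\le r}p^{ad}\min\{q^{-d},r^{-1/2}\}^n
\le2^{q^r}p^be^{-(L+1)n},
\]
by \eqref{eq:choicer} and the bound on $p^a$. Markov's inequality completes
the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
If the columns of $B$ are $m$-free, they remain so modulo $p$, by the choice
of $p$. Suppose that some set of at most $n/2$ columns is dependent modulo
$p$. A minimal such set has size $s>m$. On these columns, some $s-1$ rows span
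the row space modulo $p$ and determine a relation with $s$ nonzero
coefficients. At least $n/3$ other rows must satisfy it. By
Lemma~\ref{lem:halasz}(ii), this has probability at most
\[
4^n(2m^{-1/2})^{n/3}\le q^{-(k+2)n}.
\]
Outside this event, every nonzero kernel vector has a scalar multiple in
$\mathcal U_{n_2}$.

Let $v\in\mathcal U_{n_2}$ satisfy $Bv=0$ and
$\rho(v)>e^{\varepsilon n}q^{-n}$. We have $f_0(v)=1$,
$f_a(v)\ge p^a\rho(v)$ and $f_a(v)\le pf_{a-1}(v)$. The least $a$ with
$f_a(v)\ge3$ therefore satisfies
\[
a\ge1,\qquad3\le f_a(v)<3p,\qquad
p^a<3p/\rho(v)\le q^{n_2}e^{-\varepsilon n_2/2}.
\]
For fixed $a\ge1$, both $f_a(v)$ and membership in $\mathcal U_{n_2}$ depend
only on $v$ modulo $p^a$. By Lemma~\ref{lem:averaging}, at most
$e^{-Ln_2}p^{an_2}$ residue classes can occur. Each is annihilated by $B$
modulo $p^a$ with probability at most $(3p^{1-a})^{n_1}$. Summing over the
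$O(n)$ values of $a$ gives the bound
\[
Cn\,e^{-Ln_2}(3p)^nq^{(k+1)n}.
\]
Since $p$ does not depend on $L$, a large choice of $L$ makes this at most
$q^{-(k+2)n}$. As $q\ge2$, the two bounds sum to at most $q^{-(k+1)n}$.
\end{proof}

\section{Heights of random kernels}\label{sec:heights}

We continue to assume that $S\subset\OO$. For a nonzero vector $z$ over $K$,
let $\mathfrak a_z$ be the fractional ideal generated by its coordinates, and
define its height by
\[
H(z)^\kappa=(\Nm\mathfrak a_z)^{-1}\prod_\sigma\norm{\sigma z}_2.
\]
The height is invariant under multiplication by nonzero scalars, and
$H(z\otimes z')=H(z)H(z')$. If $B$ has independent rows, let $H(B)$ be the
height of its vector of maximal minors. For an $n\times(n+1)$ integer matrix,
this is the length of a primitive kernel vector.

\begin{proposition}\label{prop:height}
Fix $k\ge1$ and $\varepsilon>0$. For large $n$, a random $n\times(n+k)$
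matrix $B$ satisfies
\[
\PP\bigl(\rank B=n,\ H(B)\le n^{n/3}\bigr)\le e^{\varepsilon n}q^{-n}.
\]
\end{proposition}

We treat the two possible causes of small height separately. In the next two
statements $B$ is a random $n\times(n+1)$ matrix, $\Delta_j$ is the minor
omitting column $j$, and $\mathfrak t$ is the ideal generated by the
$\Delta_j$.

\begin{proposition}\label{prop:finite}
For fixed $\varepsilon>0$ and large $n$,
\[
\PP\bigl(\rank B=n,\ \Nm\mathfrak t\ge n^{n/12}\bigr)\le e^{\varepsilon n}q^{-n}.
\]
\end{proposition}

\begin{proposition}\label{prop:infinite}
For fixed $\varepsilon>0$, every $\sigma$, and large $n$,
\[
\PP\bigl(\rank B=n,\ \max_j|\sigma\Delta_j|\le n^{5n/12}\bigr)
\le e^{\varepsilon n}q^{-n}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:height} from
Propositions~\ref{prop:finite} and~\ref{prop:infinite}]
Let $z$ be the vector of maximal minors of $B$. If $H(z)\le n^{n/3}$, then
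either $\norm{\sigma z}_2\le n^{5n/12}$ for some $\sigma$, or
$\Nm\mathfrak a_z\ge n^{n/12}$. Any $n\times(n+1)$ submatrix of rank $n$
inherits the corresponding property. There are polynomially many such
submatrices, so the two propositions with $\varepsilon/2$ give the result.
\end{proof}

For large $n$, Hadamard's inequality bounds every conjugate of a minor of
order at most $n$ by $n^n$. A nonzero minor $\Delta$ therefore satisfies
\begin{align}
1\le\Nm(\Delta\OO)\le n^{\kappa n},\qquad|\sigma\Delta|\ge n^{-\kappa n}.
\label{eq:liouville}
\end{align}

\subsection{Short vectors in lattices of large determinant}

The determinant of a Euclidean lattice is its covolume in its own span; the
zero lattice has determinant one. A quotient by a primitive sublattice is
realized by orthogonal projection, and determinants multiply along such
quotients. We use the following result, which is Theorem~1.2 in \cite{RSD}.

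\begin{theorem}[Regev and Stephens-Davidowitz]\label{thm:rm}
Let $\Gamma$ be a lattice of rank $j\ge1$ all of whose sublattices have
determinant at least one. With $t=10(\log j+2)$,
\[
\sum_{y\in\Gamma}e^{-\pi t^2\norm y^2}\le\frac32.
\]
\end{theorem}

Fix a $\Z$-basis $\omega_1,\ldots,\omega_\kappa$ of $\OO$. The standard norm
on $K^n\otimes_\Q\R$ is given by $|x|^2=\sum_\sigma\norm{\sigma x}_2^2$. In
this norm $\det\OO^n=|\operatorname{disc}K|^{n/2}\ge1$, and $|x|\le C\sqrt n$
on $S^n$. The proof of the next lemma uses two steps of the canonical
filtration of a lattice; see \cite{Grayson}.

\begin{lemma}\label{lem:cover}
Fix $c\in(0,1)$ and $C_0\ge1$. Give $K^n\otimes_\Q\R$ a Euclidean norm in
which multiplication by each $\omega_i$ has operator norm at most $C_0$. Let
$\Lambda\subset\OO^n$ be an $\OO$-submodule of finite index with
$\det\Lambda\ge n^{cn}$. Suppose that $\XX\subset\Lambda$ spans $K^n$ and
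consists of vectors of norm at most $C_0\sqrt n$. Then $\XX$ is covered by
$e^{o(n)}$ $K$-subspaces of dimension at most $(1-c/(3\kappa))n$. The bound
depends only on $c,C_0,\kappa$ and $n$.
\end{lemma}

\begin{proof}
For $\lambda>0$, let $\Lambda_\lambda$ minimize
$\lambda^{-\rank\Gamma}\det\Gamma$ over all subgroups $\Gamma\subset\Lambda$,
and have maximal rank among the minimizers. The minimum exists because the
exterior powers of $\Lambda$ are discrete, and $\Lambda_\lambda$ is primitive.
Comparison with larger and with smaller subgroups shows that
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item each nonzero subgroup $\Gamma$ of $\Lambda/\Lambda_\lambda$ has
$\det\Gamma>\lambda^{\rank\Gamma}$;
\item each quotient $\Gamma$ of $\Lambda_\lambda$ by a primitive sublattice
has $\det\Gamma\le\lambda^{\rank\Gamma}$.
\end{enumerate}
Multiplication by $\omega_i$ induces a map
$\Lambda_\lambda\to\Lambda/\Lambda_{C_0\lambda}$ of norm at most $C_0$. By
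(b), its image $\Gamma$ has $\det\Gamma\le(C_0\lambda)^{\rank\Gamma}$, so
$\Gamma=0$ by (a). Thus the $K$-span $W$ of $\Lambda_\lambda$ lies in the
$\Q$-span of $\Lambda_{C_0\lambda}$.

Take $\lambda=n^{c/(3\kappa)}$. For large $n$, (b) gives
$\det\Lambda_{C_0\lambda}\le(C_0\lambda)^{\kappa n}\le n^{cn/2}$. Let $j$ be
the rank of $\Lambda/\Lambda_{C_0\lambda}$. The vectors $\omega_ix$ with
$x\in\XX$ span this quotient over $\Q$ and have norm at most $n$. Therefore
\[
n^{cn/2}\le\det(\Lambda/\Lambda_{C_0\lambda})\le n^j.
\]
Hence $j\ge cn/2$ and $\dim_KW\le(1-c/(2\kappa))n$.

By (a), Theorem~\ref{thm:rm} applies to $\lambda^{-1}(\Lambda/\Lambda_\lambda)$.
The image of $\XX$ in $\Lambda/\Lambda_\lambda$ thus has at most
\[
\tfrac32\exp\bigl\{100\pi(\log(\kappa n)+2)^2C_0^2n/\lambda^2\bigr\}=e^{o(n)}
\]
elements. Taking one subspace $W+Kx$ for each of them gives the cover.
\end{proof}

\subsection{Minors of nearly full order}

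To verify condition (ii) of Proposition~\ref{prop:exchange}, we will describe
our lattices by only $h$ linear forms, where from now on
\[
h=\lceil n^{2/3}\rceil.
\]
The next lemma makes this possible. Put
$a_\pp=\max\{\ord_\pp(s-s'):s\ne s'\in S\}$. This vanishes for all but
finitely many $\pp$, and $S$ injects into $\OO/\pp$ when $a_\pp=0$.

\begin{lemma}\label{lem:minors}
With probability at least $1-e^{-cn^{4/3}}$, a random $n\times n$ matrix $A$
has the following properties, for large $n$.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item For every $\sigma$, some $n-h$ rows of $\sigma A$ have volume at least
$e^{-Cn}n^{n/2}$.
\item If $A$ is invertible, the ideal $\mathfrak d$ generated by its minors of
order $n-h$ has $\Nm\mathfrak d\le e^{Cn}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we use Talagrand's inequality in the form of Theorem~2.1.13 in
\cite{Tao}. If $Z\in\C^n$ has independent coordinates bounded by $R$, and $f$
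is convex and $1$-Lipschitz, then
$\PP(|f(Z)-\EE f(Z)|\ge tR)\le Ce^{-ct^2}$. For an orthogonal projection $\Pi$
of rank $j$, we have $\EE\norm{\Pi\sigma X}_2^2\ge cj$. Applying the
inequality to $f=\norm{\Pi\,\cdot}_2$ gives
\[
\PP\bigl(\norm{\Pi\sigma X}_2<c\sqrt j\bigr)\le Ce^{-cj}.
\]
Call an index $i\le n-h/2$ bad if row $i$ of $\sigma A$ is at distance less
than $c\sqrt{n-i+1}$ from the span of the earlier rows. Given those rows, this
has probability at most $e^{-ch}$. The probability of at least $h/4$ bad
indices is thus at most $2^ne^{-ch^2}$. Otherwise there are at least $n-h$
good indices $i\le n-h/2$. Any $n-h$ of the corresponding rows have volume at
least $c^n\sqrt{(n-h)!}\ge e^{-Cn}n^{n/2}$.

For (ii), fix $\pp$. Expose the columns in order, maintaining a minor $\Delta$
of order $j$ with $\ord_\pp\Delta\le a_\pp j$. Start with the empty minor, and
stop when $j=n-h$. At a new column, first reveal its entries in the $j$ rows
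already used. Each of the other $n-j>h$ rows gives a bordered minor
$\pm\Delta\xi+z$, where $z$ is known and $\xi$ is a fresh entry. At most one
value of $\xi$ gives a valuation above $\ord_\pp\Delta+a_\pp$. So the column
fails to enlarge the minor with probability at most $q^{-h}$. If the process
never reaches order $n-h$, more than $h$ columns fail. This has probability at
most $2^nq^{-h^2}$.

Take a union bound over the at most $\kappa n^{\kappa n}$ primes of norm at
most $n^{\kappa n}$; this is affordable since $h^2\ge n^{4/3}$. By
\eqref{eq:liouville}, these include all divisors of $\mathfrak d$, because
$0\ne\det A\in\mathfrak d$. Hence $\ord_\pp\mathfrak d\le a_\pp n$ for every
$\pp$, which proves (ii).
\end{proof}

\subsection{Large common divisors}

\begin{lemma}\label{lem:sparse}
For every $\varepsilon>0$ there is $\delta>0$ such that, for large $n$, the
following holds with probability at least $1-e^{\varepsilon n}q^{-n}$. For
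every $\pp$ with $a_\pp=0$, any $\lfloor\delta n\rfloor$ columns of a random
$n\times(n+1)$ matrix $B$ are independent modulo $\pp$.
\end{lemma}

\begin{proof}
Put $s=\lfloor\delta n\rfloor$. Suppose that a set $J$ of $s$ columns is
dependent modulo such a prime $\pp$. Choose a set $I$ of $2s$ rows that spans
the row space of these columns both over $K$ and modulo $\pp$. If $B_{I,J}$
has rank less than $s$ over $K$, the remaining rows lie in a proper subspace
of $K^J$ determined by $B_{I,J}$. Otherwise $\pp$ divides the first nonzero
minor of order $s$ in $B_{I,J}$. By \eqref{eq:liouville}, this leaves at most
$n^2$ choices of $\pp$. For each choice, the remaining rows lie in a known
proper subspace of $(\OO/\pp)^J$. By \eqref{eq:odlyzko}, the total probability
is at most
\[
\binom{n+1}s\binom n{2s}(1+n^2)q^{-(n-2s)}.
\]
This is at most $e^{\varepsilon n}q^{-n}$ when $\delta$ is small.
\end{proof}

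\begin{proof}[Proof of Proposition~\ref{prop:finite}]
It suffices to obtain the bound $e^{3\varepsilon n}q^{-n}$. Assume that $B$
has rank $n$, that $\Nm\mathfrak t\ge n^{n/12}$, and that the conclusion of
Lemma~\ref{lem:sparse} holds.

\smallskip\noindent\textit{Choosing a column.}
For $\pp\mid\mathfrak t$, define
\[
w_\pp=\ord_\pp\mathfrak t\cdot\log\Nm\pp,\qquad
J_\pp=\{j:\ord_\pp\Delta_j=\ord_\pp\mathfrak t\}\ne\emptyset.
\]
Thus $\sum_\pp w_\pp\ge(n\log n)/12$. Divide the relation
$\sum_i(-1)^i\Delta_iB_{\cdot i}=0$ by $\Delta_j$, where $j\in J_\pp$. This
writes $B_{\cdot j}$ as a $\pp$-integral combination of the other columns. It
also shows that the columns indexed by $J_\pp$ are dependent modulo $\pp$.
Hence $|J_\pp|\ge\delta n$ whenever $a_\pp=0$.

If the primes with $a_\pp=0$ carry at least half of the total weight, we
average over $j$. Otherwise one of the boundedly many other primes carries a
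fixed proportion of the weight, and we take any $j\in J_\pp$ for that prime.
In both cases we find $j$ with
\[
\sum_{\pp:\,j\in J_\pp}w_\pp\ge c_1n\log n,
\]
where $c_1>0$ is independent of $n$. Let $y=B_{\cdot j}$, and let $A$ be the
invertible matrix formed by the other columns.

\smallskip\noindent\textit{Choosing the primes.}
At most $\kappa n$ primes have norm at most $n$. By \eqref{eq:liouville}, at
most $\kappa n$ primes of larger norm divide $\det A$. Fix $\gamma\in(0,1)$
with $\sum_{i\le\gamma n}\binom{2\kappa n}i\le e^{\varepsilon n}$. Among the
primes with $j\in J_\pp$, let $\mathcal P$ consist of the
$\lfloor\gamma n\rfloor$ heaviest, or of all of them if there are fewer. Then
$\sum_{\pp\in\mathcal P}w_\pp\ge c_2n\log n$ for a constant $c_2\in(0,1)$.
Given $A$, there are at most $e^{\varepsilon n}$ possibilities for
$\mathcal P$.

The columns of $A$ and the vector $y$ belong to
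\[
\Lambda(A,\mathcal P)=\{x\in\OO^n:A^{-1}x\text{ is $\pp$-integral for all }
\pp\in\mathcal P\}.
\]
The quotient $\OO^n/\Lambda(A,\mathcal P)$ is the $\mathcal P$-primary part of
$\OO^n/A\OO^n$, and has order at least $n^{c_2n}$.

Suppose that $A$ satisfies Lemma~\ref{lem:minors}(ii). At each
$\pp\in\mathcal P$, the $n-h$ smallest exponents in the Smith form of $A$ sum
to $\ord_\pp\mathfrak d$. Discard the corresponding cyclic summands. By the
Chinese remainder theorem, what remains is a sum of $h$ cyclic $\OO$-modules,
of order at least $e^{-Cn}n^{c_2n}$. We obtain an $\OO$-module
$\Lambda'(A,\mathcal P)\supset\Lambda(A,\mathcal P)$, depending only on $A$
and $\mathcal P$, with the following property:
\begin{align}
\OO^n/\Lambda'\text{ is a finite group of order at least $n^{c_2n/2}$,
generated by $\kappa h$ elements.}
\label{eq:family}
\end{align}

\smallskip\noindent\textit{Counting the possible columns.}
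Let $\mathcal F$ consist of the sets $\Lambda'\cap S^n$ that span $K^n$, where
$\Lambda'$ ranges over all $\OO$-submodules satisfying \eqref{eq:family}.
Lemma~\ref{lem:cover}, with the standard norm, gives condition (i) of
Proposition~\ref{prop:exchange}.

For condition (ii), let $A'\in S^{n\times n}$ be invertible. A module
$\Lambda'\supset A'\OO^n$ is determined by the dual group of $\OO^n/\Lambda'$.
This is a subgroup of the dual of $\OO^n/A'\OO^n$, generated by $\kappa h$
elements. By \eqref{eq:liouville}, there are at most
$(n^{\kappa n})^{\kappa h}=e^{o(n^2)}$ such subgroups.

Proposition~\ref{prop:exchange} and Lemma~\ref{lem:minors} now apply to $A$
for each fixed $j$. Outside an event of probability $e^{-cn^{4/3}}$, the
vector $y$ must lie in one of at most $e^{\varepsilon n}$ sets determined by
$A$, each of size at most $e^{\varepsilon n}$. Since $y$ is independent of
$A$, summing over $j$ gives the bound
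\[
e^{\varepsilon n}q^{-n}+(n+1)\bigl(e^{-cn^{4/3}}+e^{2\varepsilon n}q^{-n}\bigr)
\le e^{3\varepsilon n}q^{-n}.\qedhere
\]
\end{proof}

\subsection{Small minors}

\begin{proof}[Proof of Proposition~\ref{prop:infinite}]
Let $(F,R)=(\R,\Z)$ if $\sigma$ is real, and $(F,R)=(\C,\Z[i])$ otherwise.
Put $f=[F:\R]$. For $U\in R^{n\times h}$, define
\[
\XX_U=\{x\in S^n:\norm{U^T\sigma x}_\infty\le n^2\}.
\]
Let $\mathcal F$ consist of the sets $\XX_U$ that span $K^n$ and have
$\vol(U)\ge n^{n/13}$. We first check the hypotheses of
Proposition~\ref{prop:exchange}.

For (i), use the norm
\[
\norm x^2=|x|^2+n^{-4}\norm{U^T\sigma x}_2^2.
\]
Multiplication by each $\omega_i$ has bounded operator norm, and the elements
of $\XX_U$ have norm at most $C\sqrt n$. The standard form is
$f\norm\cdot_2^2$ on the component $F^n$ belonging to $\sigma$. The change of
norm therefore multiplies the determinant of $\OO^n$ by
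\[
\det\bigl(I_h+f^{-1}n^{-4}U^T\overline U\bigr)^{f/2}
\ge(2n^4)^{-h/2}\vol(U)\ge n^{n/14}.
\]
So Lemma~\ref{lem:cover} applies with $\Lambda=\OO^n$.

For (ii), suppose that the columns of an invertible $A'$ lie in $\XX_U$. Each
column $u$ of $U$ then satisfies $\norm{(\sigma A')^Tu}_\infty\le n^2$. The
lattice $(\sigma A')^TR^n\subset F^n$ has determinant
$|\sigma\det A'|^f\ge n^{-2\kappa n}$, by \eqref{eq:liouville}. It has a
fundamental parallelepiped in the $\ell_\infty$ ball of radius $Cn$. Comparing
volumes leaves at most $n^{Cn}$ choices of $u$, and hence at most
$n^{Cnh}=e^{o(n^2)}$ choices of $U$.

Now let $B$ belong to the event in the statement. Choose $j$ maximizing
$|\sigma\Delta_j|$. Let $y=B_{\cdot j}$, and let $A$ consist of the other
columns. By Cramer's rule, $\sigma y=(\sigma A)z$ with $\norm z_\infty\le1$.
Suppose that $A$ satisfies Lemma~\ref{lem:minors}(i), and order its rows so
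that the $n-h$ rows given there come first. Let $d_i$ be the distance of row
$n-h+i$ of $\sigma A$ from the span of the earlier rows. Then
\[
d_1\cdots d_h\le e^{Cn}n^{-n/2}|\sigma\det A|\le n^{-n/13}.
\]
Gram--Schmidt orthogonalization gives $u_1,\ldots,u_h\in F^n$ such that
$u_i^T\sigma A$ is a unit vector, coordinate $n-h+i$ of $u_i$ equals $1/d_i$,
and all later coordinates vanish. Thus $|u_i\cdot\sigma x|\le\sqrt n$ when $x$
is $y$ or a column of $A$.

Round the real and imaginary parts of all coordinates up to integers, and let
$U\in R^{n\times h}$ have the rounded vectors as columns. Its last $h$ rows
form a triangular matrix with diagonal entries $\lceil1/d_i\rceil$, so
$\vol(U)\ge n^{n/13}$. Rounding changes $u_i\cdot\sigma x$ by at most $Cn$ for
$x\in S^n$. Hence $\XX_U$ belongs to $\mathcal F$ and contains both $y$ and
the columns of $A$.

The matrix $U$ can be chosen as a function of $A$ alone. By
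Proposition~\ref{prop:exchange} and Lemma~\ref{lem:minors}, the required
property of $A$ and the bound $|\XX_U|\le e^{\varepsilon n/2}$ fail with
probability at most $e^{-cn^{4/3}}$. Summing over $j$ gives
$(n+1)(e^{-cn^{4/3}}+e^{\varepsilon n/2}q^{-n})\le e^{\varepsilon n}q^{-n}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Let $S\subset\C$ now be arbitrary, fix $k\ge1$, and put $m=q^{6k+26}$. Since
$\varepsilon$ is arbitrary, we absorb polynomial factors into
$e^{\varepsilon n}$ and rescale $\varepsilon$ without further comment.

\begin{lemma}\label{lem:specialization}
There are a number field $K$ and an injection $S\to\OO$ with the following
property. Applied to the entries of any matrix over $S$, it does not increase
the rank, and it preserves the property of having $m$-free columns.
\end{lemma}

\begin{proof}
Let $D$ be the product of all nonzero differences in $S$ and all nonzero
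determinants of order at most $m$ with entries in $S$. By the Nullstellensatz,
the quotient of $\Q[S,1/D]$ by a maximal ideal is a number field $K$. The
quotient map sends vanishing minors to zero and sends no factor of $D$ to
zero. Multiplying the image of $S$ by a common denominator places it in $\OO$.
\end{proof}

\begin{lemma}\label{lem:oneside}
Let $j\in\{k,k+1\}$ and $0\le a<j$. For fixed $\varepsilon>0$ and large $n$,
the probability that a random $n\times(n-a)$ matrix has $m$-free columns and
rank at most $n-j$ is at most $e^{\varepsilon n}q^{-jn}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:specialization}, we may assume that $S\subset\OO$. Some
$n-j$ rows span the row space. They form a matrix $B$ with the same kernel, so
$B$ has $m$-free columns. Since $a<j$, we may choose a nonzero
$v(B)\in\ker B$ as a function of $B$. The other $j$ rows must annihilate it.
By Proposition~\ref{prop:kernel}, the probability is at most
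\[
n^j\bigl(q^{-(k+1)n}+(e^{\varepsilon n}q^{-n})^j\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
We may again assume that $S\subset\OO$. Lemma~\ref{lem:oneside}, with $a=0$
and $j=k+1$, handles corank at least $k+1$.

Suppose that $M_n$ is $m$-free of rank $r=n-k$. Its array of minors of order
$r$ has rank one, by the Cauchy--Binet formula, so it has the form
$z\otimes z'$. Any $r$ independent rows of $M_n$ have a vector of maximal
minors proportional to $z'$. Any $r$ independent columns have one proportional
to $z$. Since the minors are algebraic integers, Hadamard's inequality gives
\[
H(z)H(z')=H(z\otimes z')\le\binom nk(C\sqrt n)^n.
\]
One of the two heights is therefore at most $C^nn^{n/4}\le r^{r/3}$. At the
cost of a factor two, we may assume that it is $H(z')$.

Choose $r$ independent rows, forming a matrix $B$. Then $B$ has $m$-free
columns and $H(B)\le r^{r/3}$. The other $k$ rows annihilate a nonzero kernel
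vector $v(B)$ chosen as a function of $B$. Proposition~\ref{prop:kernel}
bounds the probability that $\rho(v(B))>e^{\varepsilon n}q^{-n}$. In the
remaining case we condition on $B$ and apply Proposition~\ref{prop:height}.
The total is at most
\[
2\binom nk\Bigl(q^{-(k+1)n}
+e^{\varepsilon r}q^{-r}\,(e^{\varepsilon n}q^{-n})^k\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V\in\VV_{n,k}$, and let $J$ be the union of the supports of its vectors.
Some vector of $V$ has support $J$, so Lemma~\ref{lem:halasz}(i) gives
$|J|<q^{2k+2}$. By \eqref{eq:odlyzko}, the points of $S^J$ annihilated by $V$
span the whole annihilator of $V$ in $\C^J$. Thus $V$ is determined by a
subset of $S^J$. In particular, $|\VV_{n,k}|$ is bounded by a polynomial in
$n$.

Let $\mathcal E$ be the union of the events $V\subset\ker M_n$ and
$V\subset\ker M_n^T$ over $V\in\VV_{n,k}$. Each has probability $\rho(V)^n$
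and implies $\corank M_n\ge k$. By \eqref{eq:odlyzko}, two distinct events on
the same side intersect with probability at most $q^{-(k+1)n}$. Two events on
opposite sides confine $M_n$ to a subspace of dimension $(n-k)^2$, so they
intersect with probability at most $q^{k^2-2kn}$. Bonferroni's inequalities
give
\[
\PP(\mathcal E)=2\sum_{V\in\VV_{n,k}}\rho(V)^n+O\bigl(n^Cq^{-(k+1)n}\bigr).
\]

It remains to bound the probability that $\corank M_n\ge k$ and $\mathcal E$
fails. Theorem~\ref{thm:free} handles $m$-free matrices. By symmetry, we may
assume that the columns are not $m$-free. Choose a maximal $m$-free set of
columns, and let $a\ge1$ be the number of columns left out. Each of these lies
in the span of fewer than $m$ chosen columns.

Suppose that $a<k$. There are at most $n^k$ possibilities for the chosen set.
The chosen columns satisfy the event of Lemma~\ref{lem:oneside} with $j=k$.
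Given them, a specified omitted column lies in the span of fewer than $m$ of
them with probability at most $n^mq^{m-n}$. This case contributes
$O(e^{\varepsilon n}q^{-(k+1)n})$.

Suppose that $a\ge k$. Then some set $J$ of $km$ columns has a kernel
$V\subset\C^J$ of dimension at least $k$. This kernel is the annihilator of a
subset of $S^J$, so there are $O(n^{km})$ possibilities for $V$. Since
$\mathcal E$ fails, $V\notin\VV_{n,k}$. Hence $\rho(V)\le q^{-k-1}$, by
definition if $\dim V=k$ and by \eqref{eq:odlyzko} otherwise. This case
contributes $O(n^{km}q^{-(k+1)n})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:singularity}]
Let $S=\{-1,1\}$. If $v$ has nonzero coordinates $v_i\ne\pm v_j$, the four
sums $\pm v_i\pm v_j$ are distinct, so $\rho(v)\le1/4$. Every other nonzero
$v$ is proportional to a sign vector on its support. If the support has size
$s$, then $\rho(v)=0$ for odd $s$ and $\rho(v)=2^{-s}\binom s{s/2}$ for even
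$s$. The latter exceeds $1/4$ exactly for $s=2,4,6,8$. There are
$2^{s-1}\binom ns$ such lines for each $s$, which gives \eqref{eq:four}.

In general, the values $\rho(V)$ for $V\in\VV_{n,k}$ lie in a finite subset of
$(q^{-k-1},q^{-k}]$ independent of $n$. For the other two formulas it
therefore suffices to count the $V$ with $\rho(V)=q^{-k}$.

For signs, write the annihilator of such a $V$ as a graph over $n-k$
coordinates. Each remaining coordinate is a linear form mapping all of
$\{-1,1\}^{n-k}$ into $\{-1,1\}$, so it equals a coordinate up to sign. These
subspaces correspond to partitions of $\{1,\ldots,n\}$ into $n-k$ blocks with
relative signs in each block. Their number is
$2^k\genfrac\{\}{0pt}{1}{n}{n-k}$.

Finally, let $S$ be real and $\rho(v)=1/q$. If $v_1\ne0$, then
$-\sum_{i\ge2}v_ix_i\in v_1S$ for all $x_2,\ldots,x_n\in S$. Since
$|\alpha S+\beta S|\ge2q-1$ for $\alpha,\beta\ne0$, the support of $v$ has
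size at most two. The possible lines are spanned by $e_i-e_j$, by $e_i$ when
$0\in S$, and by $e_i+e_j$ when $S=-S$. Their contribution to \eqref{eq:main}
is $(1+O(e^{-cn}))a_n(S)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:span}]
Take $q=2$ and $k=1$. Extend the sample to $X_1,\ldots,X_{n-1}$, and let $B$
have these rows. Let $\mathcal G$ be the event that $B$ has rank $n-1$ and
$m$-free columns. Then
\[
\PP(\mathcal G^c)\le P_n+O(n^m2^{-n})=O(n^m2^{-n}).
\]
On $\mathcal G$, suppose that a sign vector $Y$ is a combination of the rows
with at least $m$ nonzero coefficients. Appending $Y$ to $B$ gives an $m$-free
singular matrix. Distinct matrices $B$ give distinct extensions. By
Theorem~\ref{thm:free}, this event has probability
$O(2^n\cdot e^{\varepsilon n}4^{-n})$.

It remains to consider $Y=\sum_{i\in I}c_iX_i$, where
$I\subset\{1,\ldots,r\}$, $2\le|I|<m$, and all $c_i\ne0$. On $\mathcal G$, the
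vector $c$ solves an invertible system of order $|I|$ with sign entries, so it
has boundedly many possible values for each $I$. For fixed $I$ and $c$, the
sum is a sign vector with probability $(2\rho((c,-1)))^n$. By the previous
proof, this is at most $2^{-n}$ unless $c$ is a sign vector of length $3$, $5$
or $7$. Lengths $5$ and $7$ contribute $O(n^5(5/8)^n)$.

Up to the sign of $c$, there are $4\binom r3$ events of length $3$, each of
probability $(3/4)^n$. On $\mathcal G$, each produces a sign vector different
from all $\pm X_i$. In a single coordinate, such an event fails when its three
signed terms agree. This has probability $1/4$, and two distinct events both
fail with probability at most $1/8$. Two distinct events therefore intersect
with probability at most $(5/8)^n$. Bonferroni's inequalities complete the
proof.
\end{proof}

\end{document}
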